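\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}
\usepackage[bookmarks=false]{hyperref}
\allowdisplaybreaks

\newcommand{\oC}{\mathbb{C}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\cC}{\mathsf{C}}
\newcommand{\cD}{\mathsf{D}}
\newcommand{\cV}{\mathsf{V}}
\newcommand{\YD}{\mathsf{YD}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rad}{rad}
\newcommand{\bref}[1]{\textbf{\textup{\ref{#1}}}}

\numberwithin{equation}{section}
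\swapnumbers
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\begin{document}

\title[Kernels of screenings and quantum groups]{Kazhdan--Lusztig duality
  for nonsimple kernels of screening operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a logarithmic Kazhdan--Lusztig correspondence in arbitrary rank
  for vertex-operator algebras that need not be simple. Let $\WW$ be the
  kernel, in a lattice vertex-operator algebra, of linearly independent
  screenings whose multiple integrals converge and whose Nichols algebra
  $\BB$ is finite-dimensional. The longest nonzero product of screenings has
  as its image the unique minimal ideal $\RR$ of $\WW$, and $\RR$ is a
  $C_2$-cofinite module. The category of $\WW$-modules, taken modulo those
  annihilated by $\RR$, is rigid and braided equivalent to the category of
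  Yetter--Drinfeld $\BB$-modules. No finiteness, rigidity, or self-duality is
  assumed of $\WW$. It follows that the factorizable small quantum groups of
  all Lie types, and the doubles of all finite-dimensional diagonal Nichols
  algebras at roots of unity, are Kazhdan--Lusztig-dual to vertex-operator
  algebras.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\begin{footnotesize}
  \tableofcontents
\end{footnotesize}

\section{Introduction}

A basic source of logarithmic conformal field theories is the kernel of
screening operators in a free-field algebra. Such a kernel is easy to define
and hard to study, because its generators and their operator products are
almost never known. The Kazhdan--Lusztig correspondence proposes to read off
its representation theory from a finite-dimensional quantum group built from
the screenings. For the $(p,1)$ models, the correspondence was found
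in~\cite{FGST1} and is now known to be an equivalence of braided
categories~\cite{GN,CLR}. For general screenings, Semikhatov and
Tipunin~\cite{ST} identified the expected answer as the category of
Yetter--Drinfeld modules over a Nichols algebra.

The $(p,q)$ models show that this answer cannot be literally correct. Their
chiral algebra has a proper ideal, with the Virasoro minimal model as the
quotient~\cite{FGST2}. Feigin, Gainutdinov, Semikhatov, and
Tipunin~\cite{FGST3} constructed the dual quantum group and matched the two
modular group representations. They also observed that the quantum group has
as many irreducible modules as the chiral algebra has irreducible modules
\emph{not annihilated by the ideal}. Much has since been learned about these
models~\cite{TW,Na,MS}.

In higher rank, the general results have been conditional. Creutzig, Lentner,
and Rupert~\cite{CLR} and Lentner~\cite{L2} derive the correspondence from
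assumptions such as finiteness and rigidity of the module category of the
kernel (see~\cite{CL} for a recent application of this approach).
McRae~\cite{Mc} has proved rigidity for simple, self-dual, $C_2$-cofinite
algebras with nonnegative weights. For a kernel of screenings, however,
simplicity and self-duality can fail, and $C_2$-cofiniteness is a problem in
its own right.

We show that the ideal of~\cite{FGST3} is a general feature of kernels of
screenings, and that with this ideal taken into account, the correspondence
holds without assumptions on the representation theory.

The data are an even lattice $L$ of full rank in a Euclidean space of
dimension $\ell$, a background charge $\rho\in L^*$, and \emph{linearly
independent} momenta $\alpha_1,\dots,\alpha_r\in L^*$. With
$h_\lambda=\frac12(\lambda,\lambda)-(\lambda,\rho)$, we require that
\begin{equation}\label{subpolar}
  h_{\alpha_i}=1,\qquad
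  h_{\alpha_{i_1}+\dots+\alpha_{i_n}}>1\quad
  \text{for all } n\geq2 \text{ and all } i_1,\dots,i_n.
\end{equation}
The inequalities say that multiple integrals of screening currents converge
absolutely. They are the form we need of Lentner's smallness
condition~\cite{L1}, and they hold, for example, if all
$(\alpha_i,\alpha_j)\geq0$.

\textit{The vertex-operator algebra.} Let $\UU$ be the lattice algebra of $L$,
with the conformal vector $\omega$ for which $e^\lambda$ has weight
$h_\lambda$. Its irreducible modules $\UU_\lambda$, $\lambda\in L^*/L$, are the
simple objects of a pointed nondegenerate braided category $\cV$. The
screenings and their kernel are
\begin{equation*}
  Q_i=\oint e^{\alpha_i}(z)\,dz:\ \UU\to\UU_{\alpha_i},\qquad
  \WW=\bigcap_{i=1}^r\ker Q_i .
\end{equation*}

\textit{The quantum group.} Let $\BB$ be the Nichols algebra with generators
$x_i$ of degree $\alpha_i$ and braiding matrix
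$q_{ij}=e^{i\pi(\alpha_i,\alpha_j)}$. It is a Hopf algebra in $\cV$. The
category $\YD(\BB)$ of its Yetter--Drinfeld modules in $\cV$ is the
representation category of a (quasi-Hopf) quantum group with the triangular
decomposition $\BB^*\otimes\oC[L^*/L]\otimes\BB$. If $\BB$ is
finite-dimensional, we let $\sigma\in L^*$ denote its top degree.

\begin{Thm}\label{thm:main}
  Let \eqref{subpolar} hold and let $\BB$ be finite-dimensional.
  \begin{enumerate}
  \item\label{claim:ideal} $\WW$ has a unique minimal nonzero ideal $\RR$. It
    is the image of a multiple screening operator $\UU_{-\sigma}\to\UU$ and is
    an irreducible $C_2$-cofinite $\WW$-module.
  \item\label{claim:irreps} There are exactly $|L^*/L|$ irreducible
    $\WW$-modules not annihilated by $\RR$. They are the socles of the
    $\UU_\lambda$.
  \item\label{claim:rigid} The modules annihilated by $\RR$ form a Serre
    subcategory of the category of grading-restricted generalized
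    $\WW$-modules. The fusion product makes the quotient $\cC$ a finite rigid
    braided tensor category with unit $\RR$ and nondegenerate braiding.
  \item\label{claim:equiv} There is a braided tensor equivalence
    \begin{equation*}
      \cC\simeq\YD(\BB),
    \end{equation*}
    which takes the $\UU_\lambda$ to the dual Verma modules.
  \item\label{claim:modular} If $\sigma+2\rho\in L$, then the duals in $\cC$
    are the contragredient modules, and $\cC$ is a modular category with the
    twist $e^{2i\pi L_0}$.
  \end{enumerate}
\end{Thm}

If $\WW$ happens to be simple, then $\WW=\RR$ is $C_2$-cofinite and $\cC$ is
its whole module category. This applies to the Feigin--Tipunin algebras
(see~\bref{sec:pq}). The main gain, however, comes from the nonsimple kernels.
A braiding matrix determines the products $(\alpha_i,\alpha_j)$ only modulo
integers, and we may now choose them as large as we wish. This gives a converse
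of the correspondence.

\begin{Thm}\label{thm:real}
  Let $\Gamma$ be a finite abelian group with a nondegenerate quadratic form
  $\mathsf q:\Gamma\to\oC^\times$. Let $g_1,\dots,g_r\in\Gamma$ define a
  finite-dimensional Nichols algebra $\BB$ in the associated pointed braided
  category, and suppose that $\chi(g_i)=\mathsf q(g_i)$ for some character
  $\chi$ of\/ $\Gamma$ and all $i$. Then $\YD(\BB)$ is braided equivalent to
  the category $\cC$ of some kernel $\WW$ as in Theorem~\bref{thm:main}. In
  particular, this holds for the representation categories of
  \begin{enumerate}
  \item the small quantum group $u_q(\mathfrak g)$, for every simple Lie
    algebra $\mathfrak g$ and every root of unity $q\neq1$ whose order is odd
    and prime to the determinant of the symmetrized Cartan matrix\textup;
  \item the Drinfeld double of $\BB\#\oC[(\oZ/l)^r]$, for every
    finite-dimensional Nichols algebra $\BB$ of diagonal type and rank $r$
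    whose braiding matrix consists of $l$th roots of unity.
  \end{enumerate}
\end{Thm}

The second family includes the quantum supergroups and the exceptional algebras
in Heckenberger's classification~\cite{He}.

\medskip

The proof is guided by the case of a finite-dimensional Hopf algebra acting on
a ring. There, the integral defines a trace map onto an ideal in the
invariants, and this ideal controls the Morita context with the smash
product~\cite{CFM}. We construct the corresponding trace by integrating
screening currents along Felder's contours~\cite{Fe}. That such integrals
factor through the quantum symmetrizer is known from~\cite{ST,L1}.

The trace supplies fields in $\WW$ with antidominant momenta, while the
dominant exponentials $e^\mu$ belong to $\WW$ for trivial reasons. We show that
the lattice modules are cofinite with respect to finitely many of these fields
and the energy--momentum tensor. The exponentials reduce each Fock space to a
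ring of symmetric polynomials, on which the Virasoro operators form a holonomic
system. The use of holonomicity to bound coinvariants follows Etingof and
Schedler~\cite{ES}. (For finite-group orbifolds, cofiniteness was recently
proved by Riesen~\cite{Ri}.) Huang's tensor product~\cite{Hu} then descends to
$\cC$, where the unit object is simple. The rigidity criterion of~\cite{Mc},
which builds on~\cite{EP}, therefore applies.

To identify $\cC$, we use the method of~\cite{CLR,L2}: we regard $\UU$ as a
commutative algebra in $\cC$ and compare $\cC$ with a relative Drinfeld center.
The method requires knowing the nonlocal $\UU$-modules. We control them by a
new invariant, the rate at which the vanishing order of $e^{m\mu}(z)$ on a
vector grows with $m$. Neither a classification of Nichols algebras nor a
knowledge of their relations is used.

\medskip

In Sec.~\ref{sec:ideal}, we construct the ideal. In Sec.~\ref{sec:cat}, we
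define the tensor structure on $\cC$ and prove that it is rigid. The quantum
group is recovered in Sec.~\ref{sec:qg}, which completes the proof of
Theorem~\bref{thm:main}. Examples and the proof of Theorem~\bref{thm:real} are
in Sec.~\ref{sec:ex}. The two free-field calculations, of the trace and of
cofiniteness, are in Appendices~\ref{app:trace} and~\ref{app:cofinite}.

\subsection*{Notation}
We write $Y(w,z)=\sum_j w_{(j)}z^{-j-1}$. Vertex-operator algebras are
$\oZ$-graded and may have negative weights. Unless stated otherwise, a module
is a grading-restricted generalized module, so $L_0$ may have Jordan cells, and
intertwining operators may be logarithmic. The contragredient of $N$ is $N'$.
For a subspace $E\subset N$, we let $\RR E$ be the span of all $v_{(j)}n$ with
$v\in\RR$ and $n\in E$. It is a submodule, by weak associativity.

The Fock space of momentum $\nu\in L^*$ is $\pi_\nu$, so that
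$\UU_\lambda=\bigoplus_{\nu\in\lambda+L}\pi_\nu$ and
$\UU_\lambda'\cong\UU_{2\rho-\lambda}$. A vector in $\pi_\nu$ of weight
$h_\nu+n$ has \emph{level} $n$. The $Q_i$ are defined on $\pi_\nu$ for $\nu$ in
\begin{equation*}
  L^\circ=\{\nu\in L^*\mid(\nu,\alpha_i)\in\oZ\ \text{for all }i\}\supset L.
\end{equation*}
We call $\mu\in L$ \emph{dominant} if $(\mu,\alpha_i)>0$ for all $i$. In that
case, $e^\mu\in\WW$.

\section{The kernel of screenings and its minimal ideal}\label{sec:ideal}

We collect what is needed about free fields in~\bref{sec:free} and about $\BB$
in~\bref{sec:nichols}. The ideal is introduced in~\bref{sec:trace}.

\subsection{Free fields}\label{sec:free}
Let $u=Pe^\mu\in\pi_\mu$, where $P$ is a polynomial in the creation operators.
Its vertex operator on $\pi_\nu$ is
\begin{equation}\label{Y0}
  Y_0(u,z)=e^\mu z^{(\mu,\nu)}E^-_\mu(z)\,{:}P(z){:}\,E^+_\mu(z),\qquad
  E^\pm_\mu(z)=\exp\Bigl(\mp\sum_{n>0}\frac{\mu_{\pm n}}{n}z^{\mp n}\Bigr),
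\end{equation}
where $P(z)$ is the corresponding polynomial in the currents and their
derivatives. Up to a nonzero constant for each pair of momenta, these operators
give the $\UU$-action and the intertwining operators $\mathscr Y$ between the
$\UU_\lambda$~\cite{DL}. For the $\UU$-action, the constants can be taken to
form a bicharacter of $L\times L^*$. Hence an operator of momentum $\beta$ that
commutes with all $Y_0(w,z)$, $w\in\WW\cap\pi_\mu$, up to the signs
$(-1)^{(\mu,\beta)}$ becomes a $\WW$-homomorphism after it is rescaled on each
Fock space. We assume this rescaling to be made.

For $\gamma\in L^\circ$, let $\WW_\gamma\subset\UU_\gamma$ be the joint kernel
of the $Q_i$. By the Leibniz rule, $\mathscr Y$ maps
$\WW_\gamma\times\WW_{\gamma'}$ to $\WW_{\gamma+\gamma'}$.

\begin{lemma}\label{lemma:span}
  Let $0\neq x\in\UU_\lambda$. Then $\mathscr Y(x,z)m\neq0$ for every nonzero
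  $m\in\UU_{\lambda'}$, and the coefficients of all these series span
  $\UU_{\lambda+\lambda'}$.
\end{lemma}

\begin{proof}
  The first statement is~\cite[Prop.~11.9]{DL}. By locality,
  $(y-z)^kY(u,y)\mathscr Y(x,z)m$ vanishes modulo the span for $u\in\UU$ and
  large $k$. The series is truncated below in $z$, so $(y-z)^k$ can be
  cancelled. The span is thus a nonzero $\UU$-submodule.
\end{proof}

\subsection{The Nichols algebra}\label{sec:nichols}
For a word $\mathbf i=(i_1,\dots,i_n)$, let
$x_{\mathbf i}=x_{i_1}\cdots x_{i_n}$. The algebra $\BB$ is the quotient of the
free algebra by the radical of the symmetric form
\begin{equation}\label{form}
  \langle x_{\mathbf i},x_{\mathbf j}\rangle
  =\sum_{\substack{s\in S_n\\ j_{s(a)}=i_a}}\
  \prod_{\substack{a<b\\ s(a)>s(b)}}q_{i_ai_b}.
\end{equation}
It has skew derivations $\partial_j$, with $\partial_jx_k=\delta_{jk}$ and
$\partial_j(xy)=(\partial_jx)y+e^{i\pi(\alpha_j,\beta)}x\,\partial_jy$ for $x$
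of degree $\beta$. The top component is a line $\BB_\sigma=\oC\Lambda$, and the
products $\BB_\beta\times\BB_{\sigma-\beta}\to\BB_\sigma$ are perfect
pairings~\cite{AG}.

\begin{lemma}\label{lemma:cyclic}
  We have $yx_j=e^{i\pi(\alpha_j,\sigma+\alpha_j)}x_jy$ for
  $y\in\BB_{\sigma-\alpha_j}$. Moreover, $\sigma+2\rho\in L^\circ$.
\end{lemma}

\begin{proof}
  Let $y=\partial_j\Lambda$. Applying $\partial_j$ to
  $x_j\Lambda=\Lambda x_j=0$ gives $\Lambda+q_{jj}x_jy=0$ and
  $yx_j+e^{i\pi(\alpha_j,\sigma)}\Lambda=0$. This proves the identity, because
  $\BB_{\sigma-\alpha_j}$ is one-dimensional. Reversal of words
  preserves~\eqref{form}, so the identity also holds with the two products
  interchanged. Hence $(\alpha_j,\sigma+\alpha_j)\in\oZ$. Finally,
  $h_{\alpha_j}=1$ means that $(\alpha_j,\alpha_j)=(\alpha_j,2\rho)+2$.
\end{proof}

\subsection{The trace and its image}\label{sec:trace}
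The element $\Lambda$ acts on Fock spaces as a multiple screening operator,
which we call the trace. Its construction, given in Appendix~\ref{app:trace},
is the only place where the inequalities in~\eqref{subpolar} are used.

\begin{prop}\label{prop:trace}
  There are linear maps $\tau:\pi_{\gamma-\sigma}\to\pi_\gamma$,
  $\gamma\in L^\circ$, such that
  \begin{enumerate}
  \item\label{tr1} $Q_i\tau=0$ for all $i$\textup;
  \item\label{tr2} $Y_0(w,z)\,\tau=(-1)^{(\mu,\sigma)}\tau\,Y_0(w,z)$ whenever
    $\mu\in L^\circ$ and $w\in\pi_\mu$ is annihilated by all the
    $Q_i$\textup;
  \item\label{tr3} $\tau e^{\gamma-\sigma}\neq0$ if all $(\gamma,\alpha_i)$ are
    sufficiently negative.
  \end{enumerate}
\end{prop}

Thus $\RR_\gamma=\tau(\UU_{\gamma-\sigma})$ is a nonzero submodule of
$\WW_\gamma$. We set $\RR=\RR_0$.

\begin{prop}\label{prop:socle}
  For $\gamma\in L^\circ$, every nonzero $\WW$-submodule $X\subset\UU_\gamma$
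  contains $\RR_\gamma$. In particular, $\RR$ is the unique minimal ideal of
  $\WW$. Furthermore,
  \begin{equation*}
    \RR\RR=\RR,\qquad \RR\,\UU_\lambda=\UU_\lambda,\qquad
    \RR'\cong\RR_{\sigma+2\rho}.
  \end{equation*}
\end{prop}

\begin{proof}
  Take $0\neq u=\sum_\nu u_\nu\in X$ with $u_\nu\in\pi_\nu$ of level at most
  $n$. Choose a dominant $\mu$ that separates the momenta occurring in $u$.
  By~\eqref{Y0},
  \begin{equation}\label{order}
    m(\mu,\nu)-n\leq\operatorname{ord}_{z=0}Y(e^{m\mu},z)u_\nu\leq m(\mu,\nu),
  \end{equation}
  and the leading coefficient has level at most $n$. For large $m$, the leading
  coefficient $x\in X$ of $Y(e^{m\mu},z)u$ therefore lies in a single space
  $\pi_{\nu+m\mu}$. Also, $Y_0(e^{\alpha_i},z)x$ is regular as soon as
  $(\alpha_i,\nu+m\mu)\geq n$. So $0\neq x\in X\cap\WW_\gamma$.

  By~\bref{lemma:span}, $\UU_{\gamma-\sigma}$ is spanned by the coefficients of
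  $\mathscr Y(x,z)\UU_{-\sigma}$. Applying $\tau$ shows that $\RR_\gamma$ is
  spanned by those of $\mathscr Y(x,z)\RR$. By skew symmetry, they lie in the
  submodule generated by $x$. Hence $\RR_\gamma\subset X$.

  The two equalities now follow from~\bref{lemma:span}. Because $\RR$ is the
  only irreducible submodule of $\UU$, its dual $\RR'$ is the only irreducible
  quotient of $\UU_{2\rho}$. By~\bref{lemma:cyclic}, $\RR_{\sigma+2\rho}$ is
  defined, and it is such a quotient.
\end{proof}

The next statement is proved in Appendix~\ref{app:cofinite}.

\begin{prop}\label{prop:cofinite}
  There is a finite set $\Phi\subset\WW$ of homogeneous vectors of positive
  weight such that, for every $k\geq1$, the subspace
  \begin{equation*}
    C_{\Phi,k}(M)=\operatorname{span}\{w_{(-j)}m\mid w\in\Phi,\ j\geq k,\ m\in M\}
  \end{equation*}
  has finite codimension in each $M=\UU_\lambda$.
\end{prop}

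The same then holds for the quotient $M=\RR$ of $\UU_{-\sigma}$. This proves
Claim~\ref{claim:ideal} in~\bref{thm:main}.

\section{The quotient category and its tensor structure}\label{sec:cat}

We call a vector or a module \emph{torsion} if $\RR$ annihilates it. The
torsion vectors in $N$ form a submodule $N_\tors$. Since $\RR\RR=\RR$, the
torsion modules form a Serre subcategory, and $\RR(\RR E)=\RR E$ for any $E$.
We call $N$ \emph{reduced} if $\RR N=N$ and $N_\tors=0$.

In the quotient category $\cC$, every module $N$ is isomorphic to the reduced
module $\RR N/(\RR N)_\tors$, and morphisms between reduced modules are just
module maps. We therefore identify $\cC$ with the category of reduced modules.
Its monomorphisms and epimorphisms are the injective and surjective maps, and
its simple objects are the irreducible nontorsion modules. It contains the
$\UU_\lambda$, and it is closed under contragredients because
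$(N')_\tors=(\RR N)^\perp$.

We prove finiteness properties in~\bref{sec:fin}, define the tensor product
in~\bref{sec:tensor}, and prove rigidity in~\bref{sec:rigid}.

\subsection{Finiteness}\label{sec:fin}
Cofiniteness passes from $\RR$ to everything that $\RR$ generates.

\begin{lemma}\label{lemma:finite}
  Let $N$ be a generalized module whose weights are bounded below, possibly
  with infinite-dimensional weight spaces. Let $E$ be a finite-dimensional
  $L_0$-stable subspace of one generalized weight space. Then $\RR E$ is
  grading-restricted and $C_1$-cofinite.
\end{lemma}

\begin{proof}
  For $\xi$ in the graded dual of $\RR E$, define
  $\tilde\xi(v\otimes n)=\langle\xi,Y(v,1)n\rangle$ on $\RR\otimes E$. For
  $w\in\Phi$, consider the rational function
  $g(y)=\langle\xi,Y(w,y)Y(v,1)n\rangle$. Its pole at $0$ has order at most
  some $d\geq0$ that depends only on $\Phi$ and $E$.

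  Let $\Xi$ be a space of functionals $\xi$ for which $g=O(y^e)$ at infinity,
  with a fixed $e$. For $j\geq d+e+2$, the function $y^d(y-1)^{-j}g(y)$ has no
  residue at $0$ or $\infty$, and hence none at $1$:
  \begin{equation*}
    \sum_{a=0}^d\binom da\tilde\xi\bigl(w_{(a-j)}v\otimes n\bigr)=0 .
  \end{equation*}
  The terms with $a>0$ have lower weight than the first one.
  By~\bref{prop:cofinite} and induction on the weight, the $\tilde\xi$ with
  $\xi\in\Xi$ span a finite-dimensional space.

  We first take $\Xi$ to be the dual of one weight space. Then $e$ exists
  because the weights are bounded below, and $\xi\mapsto\tilde\xi$ is injective
  on $\Xi$. So the weight spaces are finite-dimensional. Next, the identity
  \begin{equation*}
    L_0Y(v,1)n=Y\bigl((L_0+L_{-1})v,1\bigr)n+Y(v,1)L_0n
  \end{equation*}
  shows that the kernel of $\xi\mapsto\tilde\xi$ on the whole graded dual is
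  $L_0$-stable. It is therefore graded, and hence zero. We now take $\Xi$ to be
  the annihilator of $C_1(\RR E)$, for which $e=-1$.
\end{proof}

\begin{prop}\label{prop:finite}
  The category $\cC$ has finitely many simple objects. Every reduced module has
  finite length in $\cC$ and is $C_1$-cofinite.
\end{prop}

\begin{proof}
  In the Zhu algebra~\cite{Zh}, we have
  $\Res_z z^{-j}(1+z)^{\wt w}Y(w,z)v=0$ for $j\geq2$.
  By~\bref{prop:cofinite}, the image of $\RR$ is then a finite-dimensional
  ideal. If $S$ is irreducible and nontorsion, then $\RR n=S$ for each nonzero
  $n$ in its lowest weight space, so this ideal acts nontrivially there. Hence
  there are finitely many such $S$. Let $h_1,\dots,h_m$ be their lowest
  weights.

  A nontorsion module contains some $\RR E\neq0$, which is finitely generated
  by~\bref{lemma:finite}. An irreducible quotient of $\RR E$ is nontorsion.
  Therefore, the number of nontorsion subquotients in a chain of submodules of
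  $N$ is at most the total dimension of its spaces of weights $h_1,\dots,h_m$.
  This bounds the length in $\cC$. It also shows that a reduced $N$ is a finite
  sum of submodules $\RR E$.
\end{proof}

In particular, reduced modules are finitely generated, and the morphism spaces
in $\cC$ are finite-dimensional.

\subsection{The tensor product}\label{sec:tensor}
We use Huang's theorem~\cite{Hu}: \emph{the $C_1$-cofinite modules of any
vertex-operator algebra form a vertex tensor category, and hence a braided
monoidal category with the twist $e^{2i\pi L_0}$.} Its product $\boxtimes$
represents intertwining operators, and its associativity isomorphism converts
their products to iterates.

For an intertwining operator $\mathscr Y$ from $X\times Y$ to $Z$ and for
$v\in\RR$, the series
\begin{equation}\label{three}
  \langle\xi,Y(v,y)\mathscr Y(x,1)x'\rangle,\quad
  \langle\xi,\mathscr Y(Y(v,y-1)x,1)x'\rangle,\quad
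  \langle\xi,\mathscr Y(x,1)Y(v,y)x'\rangle
\end{equation}
are expansions of one rational function, so they vanish simultaneously. This
has two consequences. If $x$ or $x'$ is torsion, then so are the coefficients
of $\mathscr Y(x,z)x'$. If $\RR X=X$, then these coefficients lie in $\RR Z$.
For reduced $X$ and $Y$, the module
\begin{equation*}
  X\otimes Y=(X\boxtimes Y)/(X\boxtimes Y)_\tors
\end{equation*}
is therefore reduced, and $\Hom(X\otimes Y,Z)$ is the space of intertwining
operators for every reduced $Z$. By the first consequence, an iterated
$\otimes$-product is the torsion-free quotient of the iterated
$\boxtimes$-product. So associativity, braiding, and twist descend to $\cC$.

\begin{lemma}
  The module $\RR$ is a unit object for $\otimes$.
\end{lemma}

\begin{proof}
  For reduced $X$, the action $m:\RR\boxtimes X\to X$ is surjective. The two
  maps $\RR\boxtimes\RR\to\RR$ induced by the inclusion of one factor in $\WW$
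  coincide, because they do so after $\RR$ is included in $\WW$. By
  associativity, the action of $\RR$ on $\RR\boxtimes X$ is therefore
  $\id\boxtimes m$. Hence $\ker m$ is torsion, and $m$ induces
  $\RR\otimes X\cong X$. The triangle axiom is inherited from $\boxtimes$.
\end{proof}

We write $\one=\RR$ from now on. This object is simple.

\subsection{Rigidity}\label{sec:rigid}
The symmetries of intertwining operators give natural isomorphisms
\begin{equation}\label{GV}
  \Hom(X\otimes Y,\RR')\cong\Hom(X\otimes\RR,Y')\cong\Hom(X,Y').
\end{equation}
Thus $\RR'$ is a dualizing object in the sense of~\cite{BD}. In particular,
$\otimes$ has right adjoints and is right exact.

\begin{lemma}
  Each $\RR_\gamma$, $\gamma\in L^\circ$, is invertible in $\cC$.
\end{lemma}

\begin{proof}
  The lattice intertwining operators restrict to maps
  $m_\pm:\RR_{\pm\gamma}\otimes\RR_{\mp\gamma}\to\RR\WW=\one$. They are nonzero
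  by~\bref{lemma:span}, and hence are epimorphisms. A product of lattice
  intertwining operators is a nonzero multiple of the iterate. Therefore,
  $m_\pm\otimes\id$ and $\id\otimes m_\mp$ are proportional on
  $\RR_{\pm\gamma}\otimes\RR_{\mp\gamma}\otimes\RR_{\pm\gamma}$. With
  $X=\RR_\gamma\otimes\RR_{-\gamma}$, it follows that $m_+\otimes\id_X$ and
  $\id_X\otimes m_+$ are proportional. Let $K=\ker m_+$. The first of these
  maps vanishes on $K\otimes X$, and the second takes it onto $K$. Hence $K=0$.
\end{proof}

By~\bref{prop:socle}, the dualizing object $\RR'$ is invertible. So $\one$ is
also dualizing, which means that $\cC$ is an r-category. The twist gives it a
pivotal structure~\cite[Prop.~7.1]{BD}. We now
apply~\cite[Cor.~1.2]{Mc}: \emph{a locally finite abelian pivotal braided
r-category with a simple unit and finitely many simple objects is rigid.} Hence
$\cC$ is rigid, and $\otimes$ is exact.

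\section{The quantum group}\label{sec:qg}

We now recover $\BB$ from the nonlocal modules over $\UU$. These are introduced
in~\bref{sec:nonlocal}, and the simple ones are found in~\bref{sec:slopes}.
In~\bref{sec:hopf}, they are described as modules over a Hopf algebra $\NN$. We
show that $\cC\simeq\YD(\NN)$ in~\bref{sec:center} and that $\NN=\BB$
in~\bref{sec:identify}.

\subsection{Nonlocal modules and gradings}\label{sec:nonlocal}
The object $\UU$ is a commutative algebra in $\cC$. Let $\cD$ be the category
of right $\UU$-modules in $\cC$, with the product $\otimes_\UU$. The induction
functor $F:X\mapsto X\otimes\UU$ is exact and monoidal, and restriction is its
right adjoint.

Let $N\in\cD$, with the action $a$. The braiding and its inverse turn $a$ into
two left actions $a_\pm:\UU\otimes N\to N$, both commuting with $a$. Their
difference
\begin{equation*}
  \Delta_N=a_+-a_-
\end{equation*}
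is a morphism in $\cD$, natural in $N$. It vanishes on $\one\otimes N$, so it
factors through $\overline\UU\otimes N$, where $\overline\UU=\UU/\WW$ is the
cokernel of $\one\to\UU$ in $\cC$. The module $N$ is \emph{local} if
$\Delta_N=0$.

On a reduced module, an intertwining operator from $\UU\times N$ that extends
the action of $\RR$ also extends that of $\WW$, because $\WW/\RR$ is torsion.
So the objects of $\cD$ are also modules over the algebra $\UU$ in Huang's
category. By~\cite{HKL,CKM}, the local ones are exactly the modules over the
vertex-operator algebra $\UU$, with their usual tensor product and braiding.
They form the semisimple category $\cV$.

\subsubsection{Graded modules}\label{sec:graded}
The algebras $\WW$ and $\UU$ are $L$-graded. Let $\cC^\gr$, $\cD^\gr$, and
$\cV^\gr$ be the corresponding categories of $L$-graded modules and
degree-preserving maps. They are monoidal: for graded $X$ and $Y$, the torus
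$\Hom(L,\oC^\times)$ acts on $X\otimes Y$ by functoriality, and $X\otimes Y$ is
spanned by eigenvectors.

For $\lambda\in L^*$, let $\nabla_\lambda$ be the module $\UU_\lambda$ with
$\pi_{\lambda+\delta}$ placed in degree $\delta$. These are the simple objects
of the semisimple category $\cV^\gr$. It is a pointed braided category with the
group $L^*$ and the quadratic form $e^{i\pi(\lambda,\lambda)}$. We can
therefore identify it with $L^*$-graded vector spaces, with trivial associator
and with the braiding $e^{i\pi(\lambda,\lambda')}$. The screenings and the
trace give an exact sequence and an epimorphism in $\cC^\gr$:
\begin{equation}\label{felder}
  0\to\one\to\nabla_0\xrightarrow{\ (Q_i)\ }\bigoplus_i\nabla_{\alpha_i},
  \qquad\qquad \tau:\nabla_{-\sigma}\to\one .
\end{equation}

Let $Y\langle\delta\rangle$ denote the shift of the grading of $Y$ by
$\delta\in L$. For graded $X$ and $Y$ and ungraded $N$, finite generation gives
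\begin{equation}\label{degrade}
  \Hom(X,Y)=\bigoplus_{\delta\in L}\Hom^\gr(X,Y\langle\delta\rangle),\qquad
  \Hom(X,N)=\Hom^\gr(X,N\otimes_\oC\oC[L]).
\end{equation}
Here $N\otimes_\oC\oC[L]$ is a directed union of graded objects,
by~\bref{lemma:finite}. It follows, in both $\cC$ and $\cD$, that every object
is a quotient of a graded one and that projective graded objects stay
projective when the grading is forgotten.

\subsection{Slopes}\label{sec:slopes}
We fix a dominant $\mu$ and set $\epsilon=\min_i(\mu,\alpha_i)>0$. A vector $n$
of degree $\delta$ in a graded module \emph{has slope $\geq t$} if there is a
constant $C$ such that
\begin{equation*}
  \operatorname{ord}_{z=0}Y(e^{m\mu},z)n\geq m\bigl(t+(\mu,\delta)\bigr)-C
  \qquad\text{for all }m\geq1 .
\end{equation*}
A graded module has slope $\geq t$ if all its homogeneous vectors do. This
property passes to submodules and quotients. By~\eqref{order}, a nonzero graded
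submodule of $\nabla_\lambda$ has slope $\geq t$ if and only if
$t\leq(\mu,\lambda)$. By~\eqref{felder}, $\overline\UU$ has slope
$\geq\epsilon$.

\begin{lemma}\label{lemma:slope}
  Let $X,Y\in\cC^\gr$.
  \begin{enumerate}
  \item\label{sl1} If $X$ has slope $\geq s$ and $Y$ has slope $\geq t$, then
    $X\otimes Y$ has slope $\geq s+t$.
  \item\label{sl2} If $X\neq0$, then $X$ has slope $\geq t$ for some real $t$,
    but not for all $t$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $x$ and $x'$ be vectors of degrees $\delta$ and $\delta'$ and of slopes
  $\geq s$ and $\geq t$. Let $\mathscr Y$ be a degree-preserving intertwining
  operator. Let $v_0,v_1,\dots$ be the components of $\mathscr Y(x,1)x'$ whose
  weights lie in a given coset of $\oZ$, with $v_j$ of weight $h+j$. For
  homogeneous $\xi$, consider the rational function
  \begin{equation*}
    g(y)=\langle\xi,Y(e^{m\mu},y)\mathscr Y(x,1)x'\rangle .
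  \end{equation*}
  Suppose that $\langle\xi,Y(e^{m\mu},y)v_j\rangle$ is a nonzero multiple of
  $y^e$. Then $g\neq0$, and its degree at infinity is at most $e+j$. This
  degree is at least the sum of the orders of $g$ at $1$ and $0$, which are
  read off from the other two expansions in~\eqref{three}. Hence
  \begin{equation*}
    e\geq m\bigl(s+t+(\mu,\delta+\delta')\bigr)-C-j,
  \end{equation*}
  where $C$ depends only on $x$ and $x'$. So $v_j$ has slope $\geq s+t$. Such
  vectors span $X\otimes Y$, and \eqref{sl1} follows.

  Next, suppose that $Y(e^\mu,z)n$ has order at least $-k$. We show by
  induction that $Y(e^{m\mu},z)n$ has order at least $-mk$. The matrix elements
  of $(y-z)^{-m(\mu,\mu)}Y(e^\mu,y)Y(e^{m\mu},z)n$ are Laurent polynomials
  lying in $y^{-k}z^{-mk}\oC[y,z]$. At $y=z$, they give those of
  $Y(e^{(m+1)\mu},z)n$, up to a nonzero constant. So the finitely many
  generators of $X$ have slope $\geq t$ for some $t$. Since $\WW$ has slope
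  $\geq0$, the argument for \eqref{sl1}, applied to the module map, gives the
  same bound for all of $X$.

  Finally, \eqref{GV} gives a nonzero map
  $X\otimes X'\to\RR'\subset\UU_{\sigma+2\rho}$. One of its homogeneous
  components is a nonzero graded map to some $\nabla_\lambda$. If $X'$ has
  slope $\geq t'$ and $X$ has slope $\geq t$, then $t+t'\leq(\mu,\lambda)$
  by~\eqref{sl1}.
\end{proof}

\begin{prop}\label{prop:local}
  The simple objects of $\cD^\gr$ are the $\nabla_\lambda$. An extension
  $0\to\nabla_{\lambda'}\to N\to\nabla_\lambda\to0$ in $\cD^\gr$ splits unless
  $(\mu,\lambda')>(\mu,\lambda)$.
\end{prop}

\begin{proof}
  If $N$ is simple and $\Delta_N\neq0$, then $N$ is a quotient of
  $\overline\UU\otimes N$. So whenever $N$ has slope $\geq t$, it has slope
  $\geq t+\epsilon$. This contradicts~\bref{lemma:slope}, and hence $N$ is
  local. A nonsplit extension $N$ is not local, and $\Delta_N$ then induces a
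  nonzero map $\overline\UU\otimes\nabla_\lambda\to\nabla_{\lambda'}$. Hence
  $(\mu,\lambda')\geq(\mu,\lambda)+\epsilon$.
\end{proof}

\subsection{The Hopf algebra of nonlocal modules}\label{sec:hopf}
Call $N\in\cD$ flat if tensoring with $N$ over $\UU$, on either side, is exact.
The modules $FX$ are flat, and every module is a quotient of one of them. By
the usual snake lemma argument, an extension of flat modules is then flat. The
$\nabla_\lambda$ are invertible, so $\otimes_\UU$ is exact on $\cD^\gr$.

By~\bref{prop:local}, each $N\in\cD^\gr$ has a unique finite decreasing
filtration, indexed by real $t$, whose subquotient of index $t$ is a direct sum
of modules $\nabla_\lambda$ with $(\mu,\lambda)=t$. Morphisms are strictly
compatible with these filtrations. By uniqueness, the filtration on a tensor
product is the product filtration. We obtain an exact faithful monoidal functor
\begin{equation*}
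  \gr:\cD^\gr\to\cV^\gr,
\end{equation*}
which is the identity on $\cV^\gr$. A local module has a half-braiding with all
of $\cD^\gr$, and this defines a braided functor from $\cV^\gr$, with the
reversed braiding, to the Drinfeld center~\cite{Sch}. The half-braidings are
natural, so they respect the filtrations, and $\gr$ takes them to the
corresponding braidings in $\cV^\gr$.

\begin{prop}\label{prop:hopf}
  There is a Hopf algebra $\NN$ in $\cV^\gr$ such that $\cD^\gr$ and $\cD$ are
  monoidally equivalent to the categories of $\NN$-modules in $\cV^\gr$ and
  $\cV$. The local modules, with their half-braidings, correspond to the
  trivial $\NN$-modules. The augmentation ideal of $\NN$ lies in degrees
  $\beta$ with $(\mu,\beta)>0$, and
  \begin{equation}\label{bound}
    \dim\NN\leq\dim\gr(F\UU).
  \end{equation}
\end{prop}

\begin{proof}
  We first bound the length of a graded module $N$ with a simple top. The
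  cokernel of $\Delta_N$ is the largest local quotient of $N$, so the image of
  $\Delta_N$ is $\rad N$. Under the identification
  $\UU\otimes N=F\UU\otimes_\UU N$, both $a_\pm$ are actions of the algebra
  $F\UU$ in $\cD^\gr$. The one used to define $\otimes_\UU$ factors through the
  multiplication $F\UU\to\UU$. Hence $A=\gr(F\UU)$ is an augmented algebra, and
  the other action makes $\gr N$ an $A$-module, naturally in $N$, with
  $A_+\gr N=\gr(\rad N)$. So $A_+$ acts nilpotently, and $\gr N/A_+\gr N$ is
  one-dimensional. Thus $\gr N$ is cyclic, and $\dim\gr N\leq\dim A$.

  By Tannaka reconstruction for $\gr$, the category $\cD^\gr$ consists of the
  finite-dimensional comodules over a bialgebra with a split projection onto
  $\oC[L^*]$. By Radford's theorem~\cite{Ra}, this bialgebra is the
  bosonization of a bialgebra $H$ in Yetter--Drinfeld modules over the group
  $L^*$. Compatibility of $\gr$ with the half-braidings says that $L^*$ acts on
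  $H$ through the grading and the braiding bicharacter. That is, $H$ lies in
  $\cV^\gr$. By~\bref{prop:local}, $H$ is connected, and hence is a Hopf
  algebra. The dual of a finite-dimensional graded subcoalgebra of $H$ is a
  local algebra, whose regular module has a simple top. So $\dim H\leq\dim A$,
  and we take $\NN=H^*$. The statement about degrees follows from the
  filtration on the regular module.

  Shifts of the grading are given by tensoring with the central objects
  $\nabla_\delta$, $\delta\in L$, so the monoidal equivalence respects them. By
  the first formula in~\eqref{degrade}, it induces a monoidal equivalence
  between the graded projective objects, taken with ungraded morphisms. These
  objects form projective generating families on the two sides, and the tensor
  products are right exact. The equivalence thus extends to $\cD$ by taking
  cokernels.
\end{proof}

In particular, $\cD$ is a finite tensor category. Restriction to $\cC$
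preserves injective objects, because $F$ is exact. Every $X\in\cC$ embeds in
the restriction of $FX$, so $\cC$ has enough injectives. Together
with~\bref{prop:finite}, this shows that $\cC$ is a finite tensor category.

\subsection{The Yetter--Drinfeld category}\label{sec:center}
The braiding of $\cC$ lifts $F$ to a braided tensor functor from $\cC$ to the
Drinfeld center of $\cD$, whose image centralizes the local
modules~\cite{Sch,CLR}. The centralizer of the trivial modules in the center of
the category of $\NN$-modules is $\YD(\NN)$, and its Frobenius--Perron
dimension is $|L^*/L|(\dim\NN)^2$~\cite{LW}. We thus have an exact braided
tensor functor
\begin{equation*}
  \Psi:\cC\to\YD(\NN).
\end{equation*}

\begin{prop}\label{prop:equiv}
  The braiding of $\cC$ is nondegenerate, and $\Psi$ is an equivalence.
\end{prop}

\begin{proof}
  Let $X\in\cC$ be transparent, i.e., have trivial double braiding with every
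  object. Then $FX$ is local and is transparent in $\cV$, so it is a multiple
  of $\UU$. Hence $F$ is a symmetric fiber functor on the finite category of
  transparent objects. That category is then the representation category of a
  finite group and is semisimple. For a simple object $X$ in it, we have
  $\Hom(X,\UU)=\Hom_\cD(FX,\UU)\neq0$, so $X=\one$ by~\bref{prop:socle}. This
  proves nondegeneracy.

  Let $\Psi^R$ be the right adjoint of $\Psi$. The canonical isomorphisms
  \begin{equation*}
    \Psi^R(\one)\otimes X\cong\Psi^R\Psi X\cong X\otimes\Psi^R(\one)
  \end{equation*}
  identify both braidings between $X$ and $\Psi^R(\one)$ with the identity,
  because $\Psi$ is braided. So $\Psi^R(\one)$ is transparent. Since
  $\Hom(\one,\Psi^R(\one))=\oC$, it equals $\one$. Hence $\Psi^R\Psi\cong\id$,
  and $\Psi$ is fully faithful.

  The functor $F$ is surjective, and its right adjoint takes the unit to $\UU$.
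  By~\cite[Lemma~6.2.4]{EGNO} and~\eqref{bound},
  \begin{equation*}
    \FPdim\cC=\FPdim\UU\cdot\FPdim\cD
    =\dim\gr(F\UU)\cdot|L^*/L|\dim\NN\geq\FPdim\YD(\NN).
  \end{equation*}
  A fully faithful tensor functor between finite tensor categories satisfying
  this inequality is an equivalence~\cite[Prop.~6.3.3]{EGNO}.
\end{proof}

\subsection{Identification with the Nichols algebra}\label{sec:identify}
The right adjoint of the forgetful functor from $\YD(\NN)$ to $\NN$-modules
takes $N$ to $\NN\otimes N$ with the cofree coaction. By~\bref{prop:equiv},
$\Psi$ identifies it with restriction. The canonical maps
\begin{equation}\label{verma}
  \Psi(\nabla_\lambda)\to\NN\otimes\oC_\lambda
\end{equation}
to the dual Verma modules are therefore isomorphisms. They are defined in the
graded categories and so preserve the $L^*$-gradings.

We apply $\Psi$ to~\eqref{felder}. Each $Q_i$ becomes a map of cofree
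comodules, which has the form $(\id\otimes y_i)\circ\Delta_\NN$, where
$\Delta_\NN$ is the coproduct and $y_i\in\NN^*$ has degree $-\alpha_i$. The
joint kernel of these maps is $\oC1$. Dually, the $y_i$ generate the
augmentation ideal of $\NN^*$ as a one-sided ideal, and hence generate the
algebra $\NN^*$. They are nonzero because the $Q_i$ are. They are primitive
because the $\alpha_i$ are linearly independent. By the universal property of
Nichols algebras, there is a surjection of graded Hopf algebras
\begin{equation*}
  \NN^*\to\BB^* .
\end{equation*}

The trace becomes a nonzero comodule map $\NN\otimes\oC_{-\sigma}\to\oC$, that
is, an integral $t\in\NN^*$ of degree $-\sigma$. The space of integrals is
one-dimensional~\cite{Ta}. It is the socle of the regular module of the local
algebra $\NN^*$, so it is the top component and lies in every nonzero ideal.
The image of $t$ in $\BB^*$ is nonzero, because $\BB^*$ has a nonzero component
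of degree $-\sigma$. The surjection is therefore an isomorphism, and
$\NN\cong\BB$. This proves Claims~\ref{claim:rigid} and~\ref{claim:equiv}
in~\bref{thm:main}.

\subsubsection{The remaining claims}
The socle of $\BB\otimes\oC_\lambda$ as a comodule is the line $\oC_\lambda$.
So its socle in $\YD(\BB)$ is simple and determines $\lambda$ modulo $L$. Every
simple Yetter--Drinfeld module has some $\oC_\lambda$ as a quotient
$\BB$-module, and hence embeds in $\BB\otimes\oC_\lambda$. With~\eqref{verma},
this gives Claim~\ref{claim:irreps}.

If $\sigma+2\rho\in L$, then $\RR'\cong\one$, and \eqref{GV} identifies duals
with contragredients. The twist $e^{2i\pi L_0}$ is compatible with taking
contragredients and so is a ribbon structure. This gives
Claim~\ref{claim:modular}.

\section{Which quantum groups occur}\label{sec:ex}

We first consider the kernels attached to root lattices, and then prove
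Theorem~\bref{thm:real}.

\subsection{$(p,q)$ models of higher rank}\label{sec:pq}
Let $\mathfrak g$ be simply laced, with root lattice $Q_{\mathfrak g}$, simple
roots $a_i$ of squared length $2$, and Weyl vector $\rho_{\mathfrak g}$. For
coprime $p>q\geq1$, take
\begin{equation*}
  L=\sqrt{pq}\,Q_{\mathfrak g},\qquad \alpha_i=-\sqrt{q/p}\;a_i,\qquad
  \rho=\bigl(\sqrt{p/q}-\sqrt{q/p}\,\bigr)\rho_{\mathfrak g}.
\end{equation*}
The central charge is that of the $(p,q)$ minimal model of the principal
$W$-algebra. For $b=a_{i_1}+\dots+a_{i_n}$, we have
\begin{equation*}
  h_{\alpha_{i_1}+\dots+\alpha_{i_n}}
  =\frac qp\cdot\frac{(b,b)}2+\Bigl(1-\frac qp\Bigr)n,
\end{equation*}
so \eqref{subpolar} holds. The Nichols algebra is of Cartan type and is
finite-dimensional. Hence $\cC$ is the representation category of a quasi-Hopf
form of the small quantum group of $\mathfrak g$ at $e^{i\pi q/p}$.

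For $q=1$, the kernel is the Feigin--Tipunin algebra~\cite{FT,Su1}. It is
simple if $p\geq h-1$, where $h$ is the Coxeter number~\cite{Su2}. In that
case, Theorem~\bref{thm:main} gives its $C_2$-cofiniteness and determines its
whole braided category of modules.

For $\mathfrak g=s\ell(2)$, condition~\eqref{subpolar} holds for all coprime
$p,q\geq2$. The trace is then Felder's differential, and $\WW/\RR$ is the
Virasoro minimal model~\cite{Fe}. So passing to the quotient category is
necessary already in rank one. This $\WW$ contains the triplet algebra
of~\cite{FGST2}, which is cut out by a second screening.

\subsection{Proof of Theorem~\bref{thm:real}}
There is a positive-definite even lattice $L_1$ with the discriminant form
$(\Gamma,\mathsf q)$~\cite{Ni}. Lift $g_i$ to $\alpha_i'\in L_1^*$, and choose
$\rho'\in L_1^*$ with $e^{2i\pi(\rho',\,\cdot\,)}=\chi$. Then
$\frac12(\alpha_i',\alpha_i')-(\alpha_i',\rho')\in\oZ$.

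Let $L$ be the orthogonal sum of $L_1$ and $r+1$ copies of the $E_8$ lattice.
It has the same discriminant form. Choose roots $e_0,\dots,e_r$, one in each
copy, and set
\begin{equation*}
  \alpha_i=\alpha_i'+e_i+me_0 .
\end{equation*}
These momenta are linearly independent, and all their scalar products are
positive for large $m$. Since $e_i$ is a primitive vector in a unimodular
lattice, we can make $h_{\alpha_i}=1$ by adding to $\rho'$ a vector in the
$i$th copy. This does not affect the other $h_{\alpha_j}$. For the resulting
$\rho$, we have $h_{\alpha_{i_1}+\dots+\alpha_{i_n}}\geq n$, so
\eqref{subpolar} holds. The category $\cV$ and the Nichols algebra in it are
the given ones, and Theorem~\bref{thm:main} applies.

It remains to check the two families. For $u_q(\mathfrak g)$ with $q$ of order
$l$, the representation category is $\YD(\BB)$ for
$\Gamma=Q_{\mathfrak g}/lQ_{\mathfrak g}$, with the simple roots as the
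$g_i$~\cite{LW}. The condition on $l$ makes the quadratic form nondegenerate.
For the double, take $\Gamma=G\oplus\widehat G$, where $G=(\oZ/l)^r$, with the
evaluation form. The $g_i$ are the standard generators of $G$, paired with the
characters given by the braiding matrix. In both cases, the $g_i$ freely
generate a $\oZ/l$-submodule and $\mathsf q(g_i)^l=1$. Hence $\chi$ exists.

\section{Conclusions}

The quantum group of a system of screenings describes the representations of
the minimal ideal of the kernel. With the correspondence understood in this
way, simplicity of the chiral algebra plays no role, and every
finite-dimensional diagonal Nichols algebra at roots of unity has a
conformal-field-theory realization.

Some natural questions are not settled here. We have not described $\WW/\RR$,
which generalizes the minimal model, or decided when a nonsimple $\WW$ is
itself $C_2$-cofinite. We have not compared the modular group action on torus
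amplitudes with that on the quantum group center. Finally, the two screenings
in~\cite{FGST3} have momenta of opposite directions, so
Theorem~\bref{thm:main} does not cover the $(p,q)$ triplet algebra itself,
although Theorem~\bref{thm:real} applies to the Nichols algebra of these two
screenings. To treat such systems by the present method, one needs a substitute
for the dominant exponentials.

\appendix

\section{Construction of the trace}\label{app:trace}

We prove~\bref{prop:trace}. The integrals are defined in~\bref{app:integrals},
and their properties in the top degree are verified in~\bref{app:top}.

\subsection{Multiple screening integrals}\label{app:integrals}
Let $\mathbf i=(i_1,\dots,i_n)$ be a word of degree $\beta$, and set
$m_{ab}=(\alpha_{i_a},\alpha_{i_b})$. We call $i_a$ the color of the variable
$z_a$. For $u\in\pi_\nu$ and $\xi\in\pi_{\nu+\beta}'$,
\begin{equation}\label{correlator}
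  \langle\xi,Y_0(e^{\alpha_{i_1}},z_1)\cdots Y_0(e^{\alpha_{i_n}},z_n)u\rangle
  =\prod_{a<b}(z_a-z_b)^{m_{ab}}\prod_a z_a^{(\alpha_{i_a},\nu)}\cdot f(z),
\end{equation}
where $f$ is a Laurent polynomial, symmetric in the variables of each color.
Condition~\eqref{subpolar} says that
\begin{equation}\label{power}
  \sum_{\substack{a,b\in J\\ a<b}}m_{ab}+|J|-1>0
  \qquad\text{for all } J\subset\{1,\dots,n\},\ |J|\geq2 .
\end{equation}

\begin{lemma}\label{lemma:integrable}
  Let each $z_a$ run over a circle close to the unit circle. The circles may
  touch or coincide. Then $\prod_{a<b}|z_a-z_b|^{m_{ab}}$ is bounded in
  $L^{1+\eta}$ for some $\eta>0$, uniformly in the circles.
\end{lemma}

\begin{proof}
  The inequalities~\eqref{power} are strict, so it suffices to bound the $L^1$
  norm. For $k\geq1$, join $a$ and $b$ if $|z_a-z_b|\leq2^{-k}$, and let
  $\Pi_k$ be the partition into connected components. On the set of
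  configurations with a given sequence $(\Pi_k)$, the integrand is at most a
  constant times $\prod_k\prod_{J\in\Pi_k}2^{-\sum_{a<b\in J}m_{ab}}$. This set
  has measure at most a constant times $\prod_k\prod_{J\in\Pi_k}2^{-(|J|-1)}$.
  Let $K$ be the last index at which $\Pi_K$ is not discrete.
  By~\eqref{power}, the set contributes $O(2^{-cK})$ with $c>0$. The number of
  sequences with a given $K$ is bounded by a polynomial in $K$.
\end{proof}

Take nested circles $C_1,\dots,C_n$, with $C_1$ outermost, that are tangent to
the unit circle at $1$ and have no other common points. Define
$\langle\xi,S_{\mathbf i}u\rangle$ as the integral of~\eqref{correlator} over
$z_a\in C_a$, with $0<\arg z_a<2\pi$. By Cauchy's theorem, applied to one
variable at a time, it does not depend on the circles.
By~\bref{lemma:integrable}, we can let them all tend to the unit circle.

The branches are chosen so that the limit is the boundary value
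of~\eqref{correlator} from the region $|z_1|>\dots>|z_n|$. For
$z_a=e^{i\theta_a}$ and $a<b$, this means that
\begin{equation*}
  (z_a-z_b)^{m}=|z_a-z_b|^{m}\,e^{im(\theta_a+\theta_b)/2}\,e^{\pm i\pi m/2},
\end{equation*}
with the sign of $\theta_a-\theta_b$. Each pair $a<b$ with $\theta_a>\theta_b$
therefore contributes the relative factor $q_{i_ai_b}$. Symmetrizing over the
variables of each color and using~\eqref{form}, we obtain
\begin{equation}\label{torus}
  \langle\xi,S_{\mathbf i}u\rangle
  =c_\beta\int_{[0,2\pi]^n}\langle x_{\mathbf i},x_{\mathbf j(\theta)}\rangle
  \prod_{a<b}|z_a-z_b|^{m_{ab}}\prod_a e^{ik_{i_a}\theta_a}\cdot f(z)\,d\theta .
\end{equation}
Here $c_\beta\neq0$, the word $\mathbf j(\theta)$ lists the colors in the order
of increasing $\theta_a$, and
\begin{equation*}
  k_j=(\alpha_j,\nu)+\tfrac12(\alpha_j,\beta-\alpha_j)+1 .
\end{equation*}

\subsection{The top degree}\label{app:top}
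Choose $\mathbf i$ of degree $\sigma$ with $x_{\mathbf i}\neq0$ in $\BB$, and
let $\tau=S_{\mathbf i}$ on $\pi_\nu$, where $\nu=\gamma-\sigma$ and
$\gamma\in L^\circ$. Then
$e^{2i\pi k_j}=e^{-i\pi(\alpha_j,\sigma+\alpha_j)}$.

When a variable of color $j$ passes from $\theta=2\pi$ to $\theta=0$, its
letter moves from the end of $\mathbf j(\theta)$ to the beginning.
By~\bref{lemma:cyclic}, the jumps of
$\langle x_{\mathbf i},x_{\mathbf j(\theta)}\rangle$ and $e^{ik_j\theta}$
cancel. For homogeneous $u$ and $\xi$, rotating all the variables through an
angle $\varphi$ therefore multiplies the integrand in~\eqref{torus} by
\begin{equation*}
  e^{i\varphi(\sum_ak_{i_a}+\deg f)}=e^{i\varphi(\wt\xi-\wt u)} .
\end{equation*}
The integral thus vanishes unless $\wt\xi=\wt u$. So $\tau$ is a
weight-preserving map $\pi_{\gamma-\sigma}\to\pi_\gamma$.

\subsubsection{Property~\eqref{tr1}}
A matrix element of $Q_j\tau$ has one more integration, over a circle $|z|>1$.
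By~\bref{lemma:integrable}, this circle can be shrunk to the unit circle. The
result is~\eqref{torus} for the word $(j,\mathbf i)$. It vanishes because
$x_jx_{\mathbf i}=0$ in $\BB$.

\subsubsection{Property~\eqref{tr2}}
Insert $Y_0(w,y)$ on the left in~\eqref{correlator}. Since $\mu\in L^\circ$,
this replaces $f$ with $y^{(\mu,\nu)}$ times a polynomial in $y^{\pm1}$,
$z_a^{\pm1}$, and $(y-z_a)^{-1}$. Remove the factor $y^{(\mu,\nu)}$ and
integrate over the nested circles. The result $G(y)$ is holomorphic for
$y\neq0$ off the circles.

The jump of $G$ across $C_a\setminus\{1\}$ is an integral of the residue at
$z_a=y$. This residue is a correlator containing $Y_0(Q_{i_a}w,y)$, so it is
zero. Hence $G$ is holomorphic on the connected set $\oC\setminus\{0,1\}$. Up
to the removed factor, $G$ equals $\langle\xi,Y_0(w,y)\tau u\rangle$ for large
$y$ and $(-1)^{(\mu,\sigma)}\langle\xi,\tau Y_0(w,y)u\rangle$ for small $y$.
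Both expressions are finite sums of powers of $y$, because $\tau$ preserves
weights. They therefore coincide.

\subsubsection{Property~\eqref{tr3}}
For a fixed $\gamma$, the factor multiplying $f$ in~\eqref{torus} is a nonzero
integrable function on the torus, symmetric in each color. It has a nonzero
integral against some color-symmetric Laurent polynomial. Replacing $\gamma$
with $\gamma+\delta$, $\delta\in L^\circ$, multiplies this function by
$\prod_az_a^{(\alpha_{i_a},\delta)}$.

For $u=e^\nu$, we have
$f=\langle\xi,\prod_aE^-_{\alpha_{i_a}}(z_a)e^{\nu+\sigma}\rangle$. The
$\alpha_j$ are linearly independent, so as $\xi$ varies, $f$ runs over all
polynomials in the power sums of each color. These are all the color-symmetric
polynomials. If all $(\alpha_j,\delta)$ are sufficiently negative, the chosen
Laurent polynomial is of the form $\prod_az_a^{(\alpha_{i_a},\delta)}f$, and
hence $\tau e^{\gamma+\delta-\sigma}\neq0$.

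\section{Cofiniteness of the lattice modules}\label{app:cofinite}

We prove~\bref{prop:cofinite}. Choose linearly independent dominant vectors
$\mu_1,\dots,\mu_\ell$ with $h_{\mu_a}>0$, and let
$\mu_0=-m(\mu_1+\dots+\mu_\ell)$. For large $m$, we have $h_{\mu_0}>0$, and
\bref{prop:trace} gives a nonzero homogeneous $w_0\in\WW\cap\pi_{\mu_0}$. We
set
\begin{equation*}
  \Phi=\{w_0,\ e^{\mu_1},\dots,e^{\mu_\ell},\ \omega\},\qquad
  C=C_{\Phi,k}(\UU_\lambda).
\end{equation*}
The subspace $C$ is graded by momentum and weight. We show
in~\bref{app:momenta} that it contains all but finitely many Fock spaces, and
in~\bref{app:fock} that it has finite codimension in each of the others.

\subsection{Large momenta}\label{app:momenta}
Let $0\neq w=Pe^\mu\in\pi_\mu$ and $0\neq\xi\in\pi_\nu'$. We claim that the
transposed series $Y_0(w,z)^T\xi$, with coefficients in $\pi'_{\nu-\mu}$, has
degree at least $(\mu,\nu)-c$ in $z$, where $c$ depends only on $w$.

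In~\eqref{Y0}, the factor $E^+_\mu(z)^T=1+O(z^{-1})$ is applied last and does
not change the degree, so we omit it. Regard $\pi'_\nu$ as a polynomial ring in
the transposed annihilation operators, graded by the number of factors. The
operator $E_\mu^-(z)^T-1$ lowers this grading. In ${:}P(z){:}^T$, only the
annihilation parts of the currents raise it. Hence the highest component of
${:}P(z){:}^TE^-_\mu(z)^T\xi$ is $P_+(z)\,\xi_{\mathrm{top}}$. Here
$\xi_{\mathrm{top}}$ is the highest component of $\xi$, and $P_+(z)$ is the
highest homogeneous part of $P$, evaluated on the transposed annihilation parts
of the currents and their derivatives. These series are algebraically
independent, so $P_+(z)$ is a nonzero series in $z^{-1}$ that depends only on
$w$. The claim follows.

If $\xi$ annihilates $C$ and $w\in\Phi$, the same degree is at most $k-2$.
Hence $(\mu_a,\nu)$ is bounded above for $a=0,\dots,\ell$. By the choice of
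$\mu_0$, this leaves finitely many $\nu$.

\subsection{A single Fock space}\label{app:fock}
Fix $\nu$ and write $E^-_{\mu_a}(z)=\sum_{s\geq0}b_{a,s}z^s$. We identify
$\pi_\nu$ with the polynomial ring $A$ in the $b_{a,s}$, where
$1\leq a\leq\ell$ and $s\geq1$. For $u\in A$, let
$E^+_{\mu_a}(z)u=\sum_{t\geq0}u_tz^{-t}$. Then $u_0=u$, and the other $u_t$
have lower level. By~\eqref{Y0}, there is an $M$ such that
\begin{equation*}
  \sum_{t\geq0}b_{a,s+t}\,u_t\in C\qquad\text{for all } s>M,\ u\in A .
\end{equation*}
By induction on the level, $C$ contains the ideal $I$ generated by the
$b_{a,s}$ with $s>M$.

The substitution $E^-_{\mu_a}(z)=\prod_{b=1}^M(1-x_{a,b}z)$ identifies $A/I$
with the ring $\oC[x]^{S_M^\ell}$ of invariant polynomials in $\ell M$
variables. It takes $(\mu_a)_{-n}$ to $-\sum_bx_{a,b}^n$. For $n\geq1$, the
operator $L_{-n}$ acts on $A$ as the sum of a multiplication operator and the
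derivation $(\mu_a)_{-j}\mapsto j(\mu_a)_{-j-n}$. It therefore descends to
$A/I$, where it is the restriction of an invariant differential operator
\begin{equation*}
  D_n=\sum_{a,b}x_{a,b}^{n+1}\frac{\partial}{\partial x_{a,b}}+t_n(x),
  \qquad t_n\in\oC[x].
\end{equation*}
We have $L_{-n}A\subset C$ for $n\geq k$. Taking invariants of a finite group
is exact, so it suffices to show that $\oC[x]/\sum_{n\geq k}D_n\oC[x]$ is
finite-dimensional.

Let $\mathscr D$ be the Weyl algebra of $\oC[x]$, and consider the right module
$\mathscr M=\mathscr D/\sum_{n\geq k}D_n\mathscr D$. Its characteristic variety
satisfies the equations
\begin{equation*}
  \sum_{a,b}x_{a,b}^{n+1}\eta_{a,b}=0,\qquad n\geq k,
\end{equation*}
where the $\eta_{a,b}$ are the cotangent coordinates. Stratify the affine space
according to which coordinates vanish and which are equal. On a stratum of
dimension $d$, the coordinates take $d$ distinct nonzero values. By the
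Vandermonde determinant, the equations impose $d$ independent linear conditions
on $\eta$ there. So the characteristic variety has dimension at most $\ell M$,
and $\mathscr M$ is holonomic. By Bernstein's theorem, the direct image of a
holonomic module to a point has finite-dimensional
cohomology~\cite[Thm.~3.2.3]{HTT}. In particular,
\begin{equation*}
  \mathscr M\otimes_{\mathscr D}\oC[x]=\oC[x]\Big/\sum_{n\geq k}D_n\oC[x]
\end{equation*}
is finite-dimensional, as required.

\end{document}
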